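\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathcal V}
\newcommand{\NN}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathbb L}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}

\title[Soliton resolution and the energy-momentum method]{Soliton resolution and the converse of the energy-momentum method: the case of generic local Schr\"odinger systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
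We study systems of $N\ge3$ nonlinear Schr\"odinger equations on $\R^3$ whose nonlinearity is a gauge invariant function of the value of the field alone. For a residual set of such nonlinearities, we prove that the only bounded solutions that neither emit nor absorb radiation are the solitary waves. No symmetry, smallness or spectral assumption is made. It follows that every bounded solution resolves into finitely many solitary waves and a dispersive remainder. It also follows that the generalized Vakhitov-Kolokolov condition is necessary, as well as sufficient, for the orbital stability of a non-degenerate solitary wave, whatever its Morse index.
\end{abstract}
\maketitle

\section{Introduction}

The energy-momentum method shows that a relative equilibrium is orbitally stable when it minimizes the energy locally at fixed values of the conserved momenta. De Bi\`evre and Rota Nodari \cite{DR}, building on \cite{GSS,DGR}, reduce this property for symmetry groups of any dimension to an equality of two indices, $p(D^2W)=n(D^2\mathcal L)$, which generalizes the Vakhitov-Kolokolov slope condition. Two questions are left open by the method. Is a wave that violates the condition unstable? And do the relative equilibria describe the long time behaviour of the other solutions? We answer both for generic Schr\"odinger systems with at least three components on $\R^3$.

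When the two indices differ by an odd number, there is an unstable eigenvalue \cite{GSS}. When they differ by an even number, the linearized flow may be stable, and in finite dimension the nonlinear flow may be stable too. For dispersive equations one expects radiation to carry energy away, and so to destabilize every saddle point. A conjecture of this kind was made by Cuccagna \cite{C}. It is proved in \cite{C,CM} in particular settings, under spectral hypotheses and assuming the nonlinear Fermi golden rule of \cite{Si,SW}.

The second question is the soliton resolution conjecture. In the form given by Komech (see \cite{KK}), it says that solutions of a \emph{generic} equation with a given symmetry group approach relative equilibria. Resolution is known for several integrable equations (see \cite{GGM} and its references) and, in the radial case or along a sequence of times, for the energy critical wave equation \cite{DKM,DJKM}. Attraction to solitary waves is known for special models such as point nonlinearities \cite{KK}. For non-integrable Schr\"odinger equations with a local nonlinearity, Tao constructed compact attractors \cite{T1,T2}, and the part of the solution that does not scatter has been localized in various senses \cite{LS,J,HJW}. These works do not show that this part consists of solitary waves.

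Both questions meet the same obstacle: there might be solutions, such as breathers, that never radiate and yet are not solitary waves. Our main result (Theorem~\ref{thm:rigid}) is that generically there are none. The perturbations we allow are local and independent of $x$, so they keep the full Galilei invariance. Such a perturbation sees a solution only through its set of values, and the proof is a study of that set. If the set moves, a rapidly oscillating perturbation produces radiation. If it does not move, it solves an elliptic system, and generically it cannot solve a second one. This forces the solution to move rigidly. A dimension count then excludes rotation.

Section~\ref{s:set} describes the setting and Section~\ref{s:main} states the results. Section~\ref{s:lem} contains preliminary lemmas. The three steps just described occupy Sections~\ref{s:image}, \ref{s:releq} and~\ref{s:rot}, and the proofs are completed in Section~\ref{s:proofs}. Section~\ref{s:ex} gives examples and compares our results with earlier ones.

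\section{The energy-momentum method for Schr\"odinger systems}\label{s:set}

\subsection{The Hamiltonian system and its symmetries}
We view $\C^N$ as a real Euclidean space, with $z\cdot z'=\mathrm{Re}\sum z_n\bar z_n'$, and consider
\begin{equation}\label{nls}
i\pa_tu+\Delta u=f(u),\qquad f=\nabla V,\qquad u:\R\times\R^3\to\C^N .
\end{equation}
Fix $p_0\ge4/3$ and $0\le p_\infty<4$. Let $\varpi(z)=|z|^{p_0}$ for $|z|\le1$ and $\varpi(z)=|z|^{p_\infty}$ for $|z|\ge1$.

\medskip\noindent{\bf Hypothesis A.} $N\ge3$. The real function $V\in C^2(\C^N)\cap C^\infty(\C^N\setminus\{0\})$ satisfies $V(e^{i\theta}z)=V(z)$, $V(0)=0$, and $D^2V=o(\varpi)$ at $0$ and at infinity.
\medskip

These potentials form a Fr\'echet space $\V$, for the norm $\sup|D^2V|/\varpi$ together with the $C^m$ norms on compact subsets of $\C^N\setminus\{0\}$. For $j\ge2$, let $\V_j$ be the subspace of potentials supported in $\{1/j\le|z|\le j\}$. It carries the $C^\infty$ topology, and truncation shows that $\bigcup_j\V_j$ is dense in $\V$.

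Equation \eqref{nls} is locally well posed in $H^1$, with uniqueness in $L^\infty_tH^1$ \cite{Caz}. It conserves the momentum, as well as
\[
H(u)=\int\tfrac12|\nabla u|^2+V(u),\qquad M(u)=\tfrac12\int|u|^2 .
\]
Moreover $f$ maps bounded subsets of $H^1$ to bounded subsets of $L^1\cap H^{-1}$. The equation is invariant under the group $G=U(1)\times SE(3)$, under time translations and under Galilei boosts. The generators of these symmetries with time component one are
\begin{equation}\label{gen}
\X=\pa_t+(\Omega\times x+v+2tq)\cdot\nabla-i(q\cdot x+\lambda),\qquad \Omega,v,q\in\R^3,\ \lambda\in\R .
\end{equation}

\subsection{Relative equilibria and orbital stability}
A solution is a \emph{relative equilibrium} if $\X u=0$ for some $\X$ as in \eqref{gen}. It is a \emph{solitary wave} if
\begin{equation}\label{sol}
u(t,x)=e^{i\lambda t}\phi(x-vt),\qquad \phi=e^{iv\cdot x/2}Q,\qquad \Delta Q-\omega Q=f(Q),
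\end{equation}
with $0\ne Q\in H^1$ and $\omega=\lambda-|v|^2/4\ge0$. We call $\phi$ a \emph{solitary profile}. The Hessian of $H+\omega M$ at $Q$ is $\LL=-\Delta+\omega+D^2V(Q)$, and $n(\LL)$ denotes its Morse index.

Suppose that $Q$ has frequency $\omega_0>0$ and that $\mathrm{Ker}\,\LL$ is the tangent space of the orbit $G\cdot Q$. The implicit function theorem on a slice (see \cite[Section 7]{DR}) gives a $C^1$ branch $Q_\omega$ through $Q$, and every solution with frequency $\omega$ near $\omega_0$ that is close to $Q$ lies in $G\cdot Q_\omega$. Set $m(\omega)=M(Q_\omega)$.

\medskip\noindent{\bf Hypothesis B.} $\omega_0>0$, $\mathrm{Ker}\,\LL=T_Q(G\cdot Q)$, and $m'(\omega_0)\ne0$.
\medskip

Let $W$ be the critical value of the Lagrange function, as a function of the four multipliers of mass and momentum. As in \cite[Section 8.1]{DR}, $D^2W$ has three negative eigenvalues and a fourth with the sign of $m'$. Its number of positive eigenvalues is thus
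\[
p(D^2W)=1\ \text{ if }m'(\omega_0)>0,\qquad p(D^2W)=0\ \text{ if }m'(\omega_0)<0 .
\]
We call $Q$ \emph{orbitally stable} if, for every $\eps>0$, all solutions that start close enough to $Q$ in $H^1$ remain within $\eps$ of $G\cdot Q$ for all $t\ge0$.

\section{Main results}\label{s:main}

\begin{definition}
A solution $u\in L^\infty(\R;H^1)$ is \emph{nonradiating} if $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to+\infty$ and as $t\to-\infty$. We write $\NN_R(V)$ for the set of such solutions with $\sup_t\|u(t)\|_{H^1}\le R$.
\end{definition}

\begin{theorem}\label{thm:rigid}
There is a dense $G_\delta$ set $\V_*\subset\V$ such that, for $V\in\V_*$, every nonzero nonradiating solution of \eqref{nls} is a solitary wave. The same holds in each space $\V_j$.
\end{theorem}

The next two theorems hold for every $V$ with this property.

\begin{theorem}\label{thm:res}
Let $V\in\V_*$ and let $u$ be a solution with $\sup_{t\ge0}\|u(t)\|_{H^1}\le R$. Every sequence $t_n\to\infty$ has a subsequence along which
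\[
u(t_n)=\sum_{l=1}^J\phi_l(\cdot-x^l_n)+r_n .
\]
Here $0\le J\le C_VR^2$, the $\phi_l$ are solitary profiles, $|x_n^l-x_n^{l'}|\to\infty$ for $l\ne l'$, and
\[
\sup_{s\ge0}\|e^{is\Delta}r_n\|_{L^q}\to0\qquad\text{for all }2<q<6 .
\]
In particular, the $L^q$ distance from $u(t)$ to the set of sums of at most $C_VR^2$ solitary profiles tends to $0$ as $t\to\infty$.
\end{theorem}

\begin{theorem}\label{thm:conv}
Let $V\in\V_*$ and let $Q$ satisfy Hypothesis B. Then $Q$ is orbitally stable if and only if
\begin{equation}\label{VK}
p(D^2W)=n(\LL).
\end{equation}
In that case every solution starting near $Q$ converges in $L^q$, $2<q<6$, to the set of profiles $e^{iv\cdot x/2}g\cdot Q_\omega$, with $g\in G$ and $(v,\omega)$ near $(0,\omega_0)$.
\end{theorem}

\section{Useful lemmas}\label{s:lem}

\subsection{Compactness and persistence}
A nonradiating solution satisfies both Duhamel formulas (compare \cite{T2})
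\begin{equation}\label{duh}
u(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}f(u(s))\,ds=i\int_t^{\infty}e^{i(t-s)\Delta}f(u(s))\,ds .
\end{equation}
We write the first as $u=\GG f(u)$. By the dispersive estimate,
\begin{equation}\label{rate}
\|e^{-it\Delta}u(t)\|_{L^\infty}\le C|t|^{-1/2}.
\end{equation}
Conversely, \eqref{rate} implies that a bounded solution is nonradiating. We give solutions the topology of $C_{\rm loc}(\R;L^2_{\rm loc})$. If $V_n\to V$ and $u_n\in\NN_R(V_n)$, then a subsequence of $(u_n)$ converges to an element of $\NN_R(V)$. Indeed Ascoli's theorem applies, and \eqref{rate} passes to the limit.

Let $\mathcal B$ be $\V$ or $\V_j$, and let $K$ be a compact metric space of auxiliary parameters. A \emph{class} is a closed subset of $\{(V,u,\kappa):V\in\mathcal B,\ u\in\NN_R(V),\ \kappa\in K\}$. The following lemma is a form of Fort's theorem \cite{F}.

\begin{lemma}\label{lem:fort}
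Let $\mathcal C$ be a class. For $V$ outside a meagre subset of $\mathcal B$, every $(V,u,\kappa)\in\mathcal C$ \emph{persists}: given a neighbourhood $\mathcal U$ of $(u,\kappa)$, for every $V'$ near $V$ there is $(u',\kappa')\in\mathcal U$ with $(V',u',\kappa')\in\mathcal C$.
\end{lemma}

\begin{proof}
Let $\mathcal U$ run through a countable base. The set of $V$ for which $(V,u,\kappa)\in\mathcal C$ for some $(u,\kappa)\in\overline{\mathcal U}$ is closed, by the compactness just noted. Its boundary is nowhere dense. Remove these boundaries.
\end{proof}

We shall use countably many classes, indexed by integers and by boxes or balls with rational data. We call $V$ \emph{generic} if it avoids all the corresponding meagre sets.

\begin{lemma}\label{lem:sol}
(i) Let $V_n\to V$, and let $\phi_n$ be solitary profiles for $V_n$ with $\phi_n\rightharpoonup\phi\ne0$ in $H^1$. Then $\phi$ is a solitary profile for $V$, and the parameters $(v_n,\lambda_n)$ converge to those of $\phi$.

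(ii) There is $c_V>0$ such that the ball $\|\phi\|_{H^1}<c_V$ contains no solitary profile, and $H\ge0$ on this ball.
\end{lemma}

\begin{proof}
We have $iv_n\cdot\nabla\phi_n+\lambda_n\phi_n=\Delta\phi_n-\nabla V_n(\phi_n)$. The map $(v,\lambda)\mapsto iv\cdot\nabla\phi+\lambda\phi$ is injective, as one sees by Fourier transform. This gives (i). For $4/3\le\beta<4$ we have $\int|Q|^{2+\beta}\lesssim\|\nabla Q\|_2^2\|Q\|_{3\beta/2}^\beta$. Hence $\int|V(Q)|+|f(Q)\cdot Q|\le\frac14\|\nabla Q\|_2^2$ when $|Q|$ is small in $L^2\cap L^6$. Since \eqref{sol} implies $\|\nabla Q\|_2^2\le-\int f(Q)\cdot Q$, (ii) follows.
\end{proof}

\subsection{Regularity}
From here to the end of Section~\ref{s:rot}, $j$ is fixed and all potentials belong to $\V_j$. Let $\|\cdot\|_{[s]}$ be the uniformly local $H^s(\R^4)$ norm. Let $S_\mu$ be a smooth cutoff to space-time frequencies $\lesssim\mu$, and set
\[
\mathcal S(u)=\{(t,x):|u(t,x)|\ge1/(2j)\}.
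\]
A subset of $\R^4$ is \emph{sparse} if it meets a bounded number of unit lattice cubes in each slab $n\le t\le n+1$.

\begin{lemma}\label{lem:reg}
Let $u\in\NN_R(V)$. Constants below may depend on $j$ and $R$.
\begin{itemize}
\item[(i)] $u$ is bounded and H\"older continuous, and $\mathcal S(u)$ is sparse. If $(t,x)\in\mathcal S(u)$, then $u(0)$ has mass at least $c$ in the ball $B(x,C(1+|t|))$. These bounds depend only on $\|V\|_{C^2}$.
\item[(ii)] $u$ is smooth. For integers $s\ge4$, $\|u\|_{[s]}$ is bounded in terms of $\|V\|_{C^{s+1}}$. So are the local $L^2_tH^{s+1}_x$ norms of $\pa_tu$ and $\nabla u$.
\item[(iii)] Let $\tilde u\in\NN_R(V+h)$, with $\|h\|_{C^2}\le1$ and $\sup|\nabla h|\le\eps$. For every $m$ and all $\mu\ge1$,
\[
\|\tilde u-S_\mu\tilde u\|_{[0]}\le C_m(\mu^{-m}+\eps),
\]
where $C_m$ does not depend on $h$ or $\tilde u$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $f(u(t))$ is bounded in $W^{1,1}\cap H^1$. By \eqref{duh}, the dyadic piece of $u(t)$ at spatial frequency $\mu\ge1$ is bounded by
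\[
C\mu^{-1}\int_0^\infty\min(\mu^{3/2},s^{-3/2})\,ds\lesssim\mu^{-1/2},
\]
and the low frequencies are bounded too. So $u$ is bounded in $L^\infty_tC_x^{1/2}$. Being Lipschitz in time with values in $H^{-1}$, it is H\"older in $(t,x)$. Each point of $\mathcal S(u)$ therefore has a fixed amount of mass around it, which gives sparseness (a similar observation is made in \cite{HJW}). The last assertion follows from $|\frac d{dt}\|\chi u\|_2|\le2R\|\nabla\chi\|_\infty$, with $\chi$ a cutoff to the ball in question.

(ii) We claim that, with $\delta=1/16$,
\begin{equation}\label{smooth}
\|\GG g\|_{[s+\delta]}\lesssim\|g\|_{[s]}\qquad\text{if $s\ge0$ and $g$ has sparse support.}
\end{equation}
Let $\chi,\chi'$ be cutoffs to unit cubes whose times differ by $n$. The operator $\chi'\GG\chi$ has norm $O(\langle n\rangle^{-3/2})$ on $L^2$. By local smoothing \cite{CS}, it maps $L^2$ to $L^2_tH^{1/2}_x$ with a uniform bound. By the equation it also maps into $H^1_tH^{-3/2}_x$, hence into $H^{1/4}(\R^4)$. Since $\GG$ commutes with derivatives, interpolation gives the norm $O(\langle n\rangle^{-9/8})$ from $H^s$ to $H^{s+\delta}$. Summing over the cubes proves \eqref{smooth}.

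Together with Moser's inequality, this gives $\|u\|_{[s+\delta]}\le C(1+\|u\|_{[s]})$, so all these norms are finite. For integer $s$ the constant depends only on $\|V\|_{C^{s+1}}$, and interpolation with $\|u\|_{[0]}$ bounds $\|u\|_{[s]}$.

Now use $\Delta\pa_t^nu=\pa_t^nf(u)-i\pa_t^{n+1}u$. Locally, $\pa_t^nu$ and $\pa_t^nf(u)$ are bounded in $L^2_tH_x^{s-n}$. Elliptic regularity bounds $\pa_t^nu$ in $L_t^2H_x^{s-n+1}$ for $n\le s-1$, and then in $L_t^2H_x^{s-n+2}$ for $n\le s-2$.

(iii) Denote the left side by $e(\mu)$, and let $0<\theta<1$. Write $\nabla(V+h)(\tilde u)=f(S_{\mu^\theta}\tilde u)+g$. For large $\mu$ both terms are supported in $\mathcal S(\tilde u)$. The first is $O(\mu^{\theta n})$ in $\|\cdot\|_{[n]}$, and $\|g\|_{[0]}\lesssim e(\mu^\theta)+\eps$. By \eqref{smooth},
\[
e(\mu)\le C\mu^{-\delta}\big(e(\mu^\theta)+\eps\big)+C_n\mu^{-(1-\theta)n}.
\]
Thus the bound with exponent $m$ implies the bound with exponent $\delta+\theta m$. Starting from $m=0$, we reach any exponent below $\delta/(1-\theta)$, and $\theta$ is arbitrary.
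\end{proof}

By (ii), solutions that are close in $C_{\rm loc}L^2_{\rm loc}$ are locally close in any given $C^m$ norm, provided their potentials are bounded in a high enough norm.

\subsection{Unique continuation}
Smoothness of a time dependent potential is not enough for local unique continuation in Schr\"odinger equations, but Gevrey regularity is; see \cite{FLL}. We prove the simple case we need, and transfer it to generic potentials by persistence.

\begin{lemma}\label{lem:uc}
Let $V\in\V_j$ be generic, $u\in\NN_R(V)$, and $\X$ as in \eqref{gen}. If $\X u$ vanishes on a nonempty open set, then $\X u=0$.
\end{lemma}

\begin{proof}
The condition that $\X u=0$ on a given box, with the coefficients of $\X$ in a given ball, defines a class. Potentials of Gevrey order $4/3$ are dense in $\V_j$. By Lemma~\ref{lem:fort} and a passage to the limit, it is enough to prove the assertion for every such potential.

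Let $a_n=\|\pa_t^nu\|_{[3]}$, and note that $\|\cdot\|_{[3]}$ is an algebra norm. By \eqref{smooth}, $\|\pa_t^nu\|_{[3+\delta]}\lesssim a_n+\rho_n$, where $\rho_n=\|\pa_t^nf(u)-Df(u)\pa_t^nu\|_{[3]}$. Interpolating with $\|\pa_t^nu\|_{[2]}\lesssim a_{n-1}$ gives $a_n\lesssim a_{n-1}+\rho_n$. Put $b_n=a_n/n!^{4/3}$. Fa\`a di Bruno's formula and the inequality $m!\,n_1!\cdots n_m!\le(n_1+\dots+n_m)!$, for $n_i\ge1$, yield
\[
b_n\le Cb_{n-1}+\sum_{m\ge2}C^m\sum_{n_1+\dots+n_m=n}b_{n_1}\cdots b_{n_m}\qquad(n\ge2).
\]
So $b_n$ is at most the $n$th Taylor coefficient of the analytic solution of $B=b_1z+CzB+C^2B^2/(1-CB)$ with $B(0)=0$. Hence $a_n\le C^nn!^{4/3}$.

The function $w=\X u$ satisfies $|i\pa_tw+\Delta w|\le C|w|$ and has the same Gevrey regularity in time, locally in $L^2$. Suppose it vanishes near $(t_0,x_0)$. Given $L>1$, the elliptic Carleman estimate \cite[Chapter 28]{H} reads
\[
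\mu^{3/2}\|e^{\mu\psi}g\|_2\lesssim\|e^{\mu\psi}\Delta g\|_2\qquad(\mu\text{ large}).
\]
It holds for $g$ supported in a fixed annulus $c\le|x-x_0|\le L+1$, with $\psi=e^{-\beta|x-x_0|^2}$ and $\beta$ large. Let $\psi_L$ be the value of $\psi$ at radius $L$.

Take $g=\chi_0(t)\chi_1(x)w$, where $\chi_0$ is a Gevrey cutoff near $t_0$ and $\chi_1=1$ for $|x-x_0|\le L$. Put $F=e^{\mu(\psi-K(t-t_0)^2)}g$, with $K$ so large that the exponent is negative on $\operatorname{supp}\chi_0'$. In $L^2(\R^4)$ we obtain
\[
\mu^{3/2}\|F\|\lesssim\|\pa_tF\|+\mu\|F\|+e^{\mu\psi_L}.
\]
Also $\|\pa_t^nF\|\le e^{C\mu}C^nn!^{4/3}$, and $\|\pa_tF\|\le\Lambda\|F\|+\Lambda^{1-n}\|\pa_t^nF\|$ for all $\Lambda>0$. With $\Lambda=\mu^{7/5}$ and $n=\lceil\mu\rceil$, the last term tends to zero. Thus $\|F\|\lesssim e^{\mu\psi_L}$, and $w(t_0,x)=0$ for $|x-x_0|<L$.

So $w$ vanishes on a time slab. For small $\sigma$, the solutions $e^{\sigma\X}u$ and $u$ then agree at time $t_0$, hence at all times.
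\end{proof}

\section{The image of a nonradiating solution does not move}\label{s:image}

Let $Z=(\C^N\setminus\{0\})/U(1)$, a manifold of dimension $2N-1\ge5$. We identify functions on $Z$ with gauge invariant functions, and write $[u]$ for the projection of $u$ to $Z$.

Let $V\in\V_j$ be generic and $0\ne u\in\NN_R(V)$. By \eqref{duh}, the set $\mathcal O(u)=\{1/j<|u|<j\}$ is not empty. Let $r$ be the largest rank of $d_x[u]$ on $\mathcal O(u)$. Since $u(t,x)\to0$ as $|x|\to\infty$, we have $1\le r\le3$.

A pair $(t_0,z_0)$ with $1/j<|z_0|<j$ is \emph{regular} if the compact set $\Sigma=\{x:[u](t_0,x)=z_0\}$ is not empty and $d_x[u]$ has rank $r$ on it. Regular pairs exist, because the image under a smooth map of the set where its rank is at most $r-1$ has Hausdorff dimension at most $r-1$ \cite[3.4.3]{Fe}. By compactness, all pairs $(t,[u](t,x))$ near a regular pair are regular.

For a regular pair, $\Sigma$ is a closed manifold of dimension $3-r$ with finitely many components $\Sigma_i$. By the constant rank theorem, near $\{t_0\}\times\Sigma_i$ we have
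\begin{equation}\label{tube}
[u](t,x)=P_i(t,Y_i(t,x)).
\end{equation}
Here $Y_i$ consists of $r$ coordinates of $[u]$ centred at $z_0$, $P_i(t,\cdot)$ is an embedding, and $Y_i(t,\cdot)$ is a trivial fibration with fibre $\Sigma_i$ over a ball.

\begin{proposition}\label{prop:image}
If $(t_0,z_0)$ is regular, the space-time differential $d[u]$ has rank $r$ near $\{t_0\}\times\Sigma$. In other words, the $P_i$ do not depend on $t$.
\end{proposition}

\subsection{An orthogonality relation}
We first show that the force exerted by a small perturbation on a nonradiating solution is almost orthogonal to fast plane waves.

Fix intervals $0\in I'\Subset I$, a length $L>1$, a compact interval $\mathcal J\subset(0,\infty)$ and a vector $\zeta\in\C^N$. Given a unit vector $e$, write $x=(x_1,x^\perp)$ with $x_1=e\cdot x$. For large $k$ and $\nu\in\mathcal J$, put
\[
\kappa=\nu k,\qquad\vartheta=\kappa x_1-\kappa^2t,\qquad K^\pm=\{|x^\perp|\le2L,\ L\le\pm x_1\le2L\}.
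\]
Let $\tilde u\in\NN_R(V+h)$, where $\|h\|_{C^{100}}\le1$ and $\sup|\nabla h|\le\eps$. Assume that
\begin{gather}
\mathcal S(\tilde u)\cap(I\times B_{4L})\subset I\times B_{L-1},\label{g1}\\
t\in I',\ \tau>0,\ (t\pm\tau,x)\in\mathcal S(\tilde u)\ \Longrightarrow\ \operatorname{dist}(x\mp2\kappa\tau e,K^\pm)\ge1+k^{1/2}\tau .\label{g2}
\end{gather}
Condition \eqref{g2} says that a beam of velocity $2\kappa e$ through $B_L$ meets no other part of $\mathcal S(\tilde u)$.

Let $u^\flat=S_{\sqrt k}\tilde u$. Write $D^2V(u^\flat)w=A_1w+A_2\bar w$ with complex matrices $A_1,A_2$, and let $D=i\pa_t+\Delta-A_1$. Choose a cutoff $\chi_0(t,x^\perp)$ supported in $I'\times\{|x^\perp|<2L\}$ and equal to $1$ near $\{0\}\times\{|x^\perp|\le L\}$. Set $b_0=\chi_0\zeta$ and $b_0'=b_1'=0$, and define
\[
2i\pa_1b_{n+1}=-Db_n+A_2\overline{b_n'},\qquad 2b'_{n+2}=-2i\pa_1b'_{n+1}+Db'_n-A_2\overline{b_n},
\]
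with $b_{n+1}=0$ at $x_1=-L$. With $\chi_1\in C_c^\infty(-2L,2L)$ equal to $1$ on $[-L,L]$, put
\[
\Psi=\chi_1(x_1)\sum_{n=0}^8\kappa^{-n}\big(e^{i\vartheta}b_n+e^{-i\vartheta}b_n'\big).
\]

\begin{lemma}\label{lem:orth}
There are $C$ and a positive sequence $\eta_k=O(k^{-\infty})$, independent of $h,\tilde u,e,\nu$, such that
\[
\Big|\iint\nabla h(\tilde u)\cdot\Psi\Big|\le C(\eps k^{-6}+\eps^2)+\eta_k .
\]
\end{lemma}

\begin{proof}
All terms $O(k^{-\infty})$ below are uniform in $h,\tilde u,e,\nu$. Let $w=\tilde u-u^\flat$, so that $\|w\|_{[0]}\le C_m(\eps+k^{-m})$ for every $m$, by Lemma~\ref{lem:reg}(iii). Letting $m$ increase slowly with $k$, we get $\|w\|_{[0]}\le k^{1/100}\eps+O(k^{-\infty})$. One more use of the recursive inequality in the proof of that lemma, with $\theta=1/2$ and the same slow choice of $m$, removes the factor $k^{1/100}$. Thus
\[
\|w\|_{[0]}\le C\eps+O(k^{-\infty}).
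\]
Derivatives of order $m$ of $u^\flat,b_n,b_n'$ are $O(k^{C+m/2})$. Integrating by parts in $x_1$, we see that their products with $e^{\pm i\vartheta}$ have integral $O(k^{-\infty})$. Derivatives of order at most $25$ are bounded, by Lemma~\ref{lem:reg}(ii).

The operator $\mathcal P=i\pa_t+\Delta-D^2V(u^\flat)$ is symmetric, and
\[
\mathcal P\tilde u=\nabla h(\tilde u)+\big(f(u^\flat)-D^2V(u^\flat)u^\flat\big)+O(|w|^2).
\]
Hence $\iint\nabla h(\tilde u)\cdot\Psi=\iint\tilde u\cdot\mathcal P\Psi+O(\eps^2)+O(k^{-\infty})$. By construction and \eqref{g1},
\[
\mathcal P\Psi=e^{i\vartheta}(c^++c^-)+\kappa^{-7}(e^{i\vartheta}E+e^{-i\vartheta}E').
\]
Here $E,E'$ are bounded, and $c^\pm$ is supported in $I'\times K^\pm$ and is $O(k)$ in $C^{20}$. Splitting $\tilde u=u^\flat+w$ shows that $E$ and $E'$ contribute $O(\eps k^{-7})+O(k^{-\infty})$.

For $c^-$ we use the first formula in \eqref{duh}, with the source written as $f(u^\flat)+g$. Both terms are supported in $\mathcal S(\tilde u)$, and $\|g\|_{[0]}\le C\eps+O(k^{-\infty})$. Since
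\[
\|\pa_x^me^{i\tau\Delta}f(u^\flat(s))\|_\infty\lesssim k^{1+m/2}\langle\tau\rangle^{-3/2},
\]
the term $f(u^\flat)$ contributes $O(k^{-\infty})$. The contribution of $g$ is at most
\[
\int_{I'}\int_0^\infty\!\!\int|g(t-\tau,x)|\,\big|(e^{-i\tau\Delta}c^-(t))(x+2\kappa\tau e)\big|\,dx\,d\tau\,dt .
\]
By \eqref{g2} and twenty integrations by parts in the Schr\"odinger kernel, the second factor is $O(k\tau^{-3/2}\min(\tau,k^{-1/2})^{20})$. Since $g$ has sparse support, the integral is $O(k^{-6}\|g\|_{[0]})$. For $c^+$ we argue in the same way with the second formula in \eqref{duh}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:image}}
Take $t_0=0$. Since regularity is an open condition, it is enough to show that $\pa_tP_i(0,0)$ lies in the range of $d_yP_i(0,0)$. Suppose this fails for $i=1$.

\emph{The perturbation.} In coordinates centred at $z_0$, choose a linear form $\ell$ that vanishes on the range of $d_yP_1(0,0)$ but not on $\pa_tP_1(0,0)$. Put $\Phi(z)=\ell(z)-C|z|^2$ with $C$ large. For each $i$, the point $y=0$ is either not critical for $\Phi\circ P_i(0,\cdot)$, or a non-degenerate maximum. In the second case, the Morse lemma gives coordinates $x=X(t,p,y)$, with $p\in\Sigma_i$ and $y\in\R^r$, in which
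\begin{equation}\label{morse}
\Phi(u)=c_i(t)-|y|^2,\qquad c_i(0)=0 .
\end{equation}
This case occurs for $i=1$, and $c_1'(0)\neq0$.

Choose a real even Schwartz function $\beta\not\equiv0$ with $\hat\beta\in C_c^\infty(\R\setminus\{0\})$. Choose $\mathcal J$ so that $\hat\beta(\nu^2/c_1'(0))\ne0$ for $\nu\in\mathcal J$. Let $\chi$ be a cutoff on $Z$ equal to $1$ near $z_0$. We take $\operatorname{supp}\chi$ and $I$ so small that $\chi(u)$ is supported in the neighbourhoods just described for $t\in\bar I$. We also require, on $\bar I$, that $c_i'\ne0$ if $c_i'(0)\ne0$, and that $|\sigma c_i'|<\nu^2/2$ for $\sigma\in\operatorname{supp}\hat\beta$, $\nu\in\mathcal J$, if $c_i'(0)=0$. Fix $L$ so that $|u|<1/(3j)$ for $t\in\bar I$ and $|x|\ge L-1$. Let $\eta_k$ be given by Lemma~\ref{lem:orth} for $\zeta$ in a real basis of $\C^N$, and set
\[
V_k=V+\eta_k^{1/2}h_k,\qquad h_k=k^{-2}\chi\,\beta(k^2\Phi).
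\]
Then $\nabla h_k$ is bounded and $V_k\to V$ in $\V_j$.

The condition that $d_x[u]$ has rank at most $r$ on $\mathcal O(u)$ defines a class. So there are $u_k\in\NN_R(V_k)$ satisfying it, with $u_k\to u$ in $C^\infty_{\rm loc}$. Because of the rank condition, \eqref{tube} and \eqref{morse} hold for $u_k$, with data $X_k,c_{i,k}$ that converge smoothly.

\emph{The direction.} Condition \eqref{g1} holds for large $k$. For an open dense set of directions $e$, the function $e\cdot x$ is Morse on $\Sigma$ with distinct critical values. Suppose that \eqref{g2} fails for $u_k$ at a point $(s,x)$, for some $\nu\in\mathcal J$. Then
\[
x=\pm2\kappa\tau e+O(1+k^{1/2}\tau),\qquad |x_1|>L-1 .
\]
If $s\in I$, local convergence forces $|x|\to\infty$. If $s\notin I$, then $\tau\gtrsim1$ and again $|x|\to\infty$. In both cases $1+|s|=o(|x|)$ and $x/|x|\to\pm e$. By Lemma~\ref{lem:reg}(i), $u_k(0)$ has mass at least $c$ in a ball of radius $o(|x|)$ about $x$.

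For non-parallel directions these balls are disjoint when $k$ is large. Among more than $R^2/c$ fixed non-parallel directions, one therefore satisfies \eqref{g2}. Passing to a subsequence, we fix such a direction $e$ with the Morse property. Lemma~\ref{lem:orth} gives, for every $\zeta$,
\begin{equation}\label{small}
\iint\nabla h_k(u_k)\cdot\Psi=O(k^{-6})\qquad\text{uniformly for }\nu\in\mathcal J .
\end{equation}

\emph{The emitted wave.} Write $\beta$ and $\beta'$ as Fourier integrals in a variable $\sigma$. The terms of \eqref{small} then have the phase $\sigma k^2\Phi(u_k)-\vartheta$, up to complex conjugation. Near a non-critical component, this phase is non-stationary in $x$. Near a critical one, it equals
\[
k^2\Big(\sigma\big(c_{i,k}(t)-|y|^2\big)+\nu^2t-\frac\nu k\,e\cdot X_k(t,p,y)\Big).
\]
If $c_i'(0)=0$, it is non-stationary in $t$. Otherwise, let $t_{i,k}$ be the zero of $c_{i,k}$. Without its last term, the phase has a unique critical point in $(y,t,\sigma)$, namely $(0,t_{i,k},-\nu^2/c'_{i,k}(t_{i,k}))$, and this point is non-degenerate. We apply stationary phase \cite[Theorem 7.7.6]{H}, treating $1/k$ in the last term as a parameter. The result is
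\[
k^{-r-2}e^{i\kappa^2t_{i,k}}\int_{\Sigma_i}e^{-i\kappa e\cdot X_k(t_{i,k},p,0)}a_k(p,\nu)\,dp ,
\]
with amplitudes $a_k$ that converge smoothly. Stationary phase in $p$ gives a further factor $k^{-(3-r)/2}$. The terms of $\Psi$ with $n\ge1$, and the term containing $\nabla\chi$, are smaller by at least a factor $k^{-1}$.

Since $r+2+(3-r)/2\le5$, estimate \eqref{small} for $\zeta$ and $i\zeta$ implies
\begin{equation}\label{sum}
\sum_p\alpha_p(\nu)\,e^{i(k^2\nu^2t_{p,k}-k\nu x_{p,k})}\to0\qquad\text{uniformly on }\mathcal J .
\end{equation}
The sum runs over the critical points $p$ of $e\cdot x$ on the contributing components, $t_{p,k}$ is the corresponding $t_{i,k}$, and $x_{p,k}\to e\cdot p$. The $\alpha_p$ are smooth. For $p\in\Sigma_1$, $\alpha_p(\nu)$ is a nonzero multiple of $\hat\beta(\nu^2/c_1'(0))$ times the Hermitian product of $\nabla\Phi(u(0,p))$ and $\zeta$.

Fix a critical point $p_*\in\Sigma_1$ and take $\zeta=\nabla\Phi(u(0,p_*))\neq0$. Multiply \eqref{sum} by the conjugate of the term $p_*$ and integrate over $\mathcal J$. Each cross term has a phase of degree at most two in $\nu$ whose linear coefficient tends to infinity, so it tends to zero by van der Corput's lemma. Hence $\int_{\mathcal J}|\alpha_{p_*}|^2=0$, a contradiction. \qed

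\section{From stationary images to relative equilibria}\label{s:releq}

\subsection{The equation of the image}
We say that $u$ is \emph{stationary of rank $r$} near a point of $\mathcal O(u)$ if $d[u]$ and $d_x[u]$ both have rank $r\ge1$ there. The local image of $[u]$ is then a graph
\[
\MM=\{w=g(y)\},\qquad y\in\R^r,\quad w\in\R^{2N-1-r},
\]
in a chart $(y,w)$ taken from a fixed countable atlas of $Z$. Put
\[
Y=y(u),\qquad\gamma^{ab}=\nabla Y^a\cdot\nabla Y^b,\qquad n^\alpha=\nabla w^\alpha-\pa_ag^\alpha\,\nabla y^a\in\C^N .
\]
Repeated indices are summed. Apply $\Delta$ to $w^\alpha(u)=g^\alpha(y(u))$ and use \eqref{nls}. This gives
\begin{equation}\label{graph}
\gamma^{ab}\pa_{ab}g^\alpha=\mathsf G^\alpha+\mathsf B^\alpha,\qquad\mathsf G^\alpha(y)=(n^\alpha\cdot\nabla V)(y,g(y)),
\end{equation}
where $\mathsf B$ is a smooth function of $(u,\pa_tu,\nabla u,\pa g)$ that does not involve $V$.

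The conditions $|u|\ge1/j$ and $\operatorname{rank}d[u]\le r$ on a closed box define a class. Its elements $(V',u')$ with $V'$ near $V$ in $C^{10}$ and $u'$ near $u$ are again stationary of rank $r$, with nearby graphs. We call them \emph{nearby elements}.

A \emph{section} is obtained by freezing $t$ and $3-r$ of the space coordinates, in such a way that $Y$ is a coordinate system in the remaining ones. By Lemma~\ref{lem:reg}(ii) and Fubini's theorem, within any fixed distance of a given section there is one on which, as functions of $y$,
\begin{equation}\label{sect}
\|g\|_{H^{s+2}}+\|\gamma\|_{H^{s+1}}+\|\mathsf B\|_{H^{s+1}}\le C(\|V'\|_{C^{s+1}})\qquad(s\ge10).
\end{equation}
The next lemma says that generically $g$ satisfies no second order equation that is free of $V$.

\begin{lemma}\label{lem:second}
Let $u$ be stationary of rank $r$ near a point where $Y=y_0$. Suppose that $u$ persists in a class whose nearby elements are stationary of rank $r$ and satisfy, near $y_0$, a scalar equation
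\[
\Lambda g:=\Lambda^{ab}_\alpha\pa_{ab}g^\alpha=\rho,\qquad\Lambda^{ab}_\alpha=\Lambda^{ba}_\alpha .
\]
Suppose that, for each $s\ge10$, this equation can be chosen with $\Lambda^{ab}_\alpha$ and $\rho$ bounded in $H^{s+1}$ in terms of $\|V'\|_{C^{s+1}}$. Suppose also that $\Lambda^{ab}_\alpha$ is uniformly close to a constant $\bar\Lambda^{ab}_\alpha$ when the neighbourhoods are small. Then $\bar\Lambda=0$.
\end{lemma}

\begin{proof}
Assume $\bar\Lambda\ne0$. For a function $\psi$ on $Z$, put $\eta_a=\pa_a[\psi(y,g(y))]$ and $\zeta^\alpha=n^\alpha\cdot\nabla\psi$. These are the tangential and normal parts of $d\psi$, so they can be prescribed at $y_0$. We choose $\psi$, and then the neighbourhoods, so that $|\Lambda^{ab}_\alpha\eta_a\eta_b\zeta^\alpha|\ge c$ and, say, $|\eta_1|\ge c$ for all nearby elements.

By persistence, there is $s\ge10$ such that every potential close enough to $V$ in $C^{s+1}$ has such an element. We apply this to
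\[
V_k=V+k^{-s-3/2}\chi\cos(k\psi),
\]
where the cutoff $\chi$ equals $1$ in the region considered.

Let $\mathsf D=\gamma^{ab}\pa_{ab}$, taken on a section that satisfies \eqref{sect}. By \eqref{graph},
\[
\Lambda\mathsf G=\mathsf D\rho+[\Lambda,\mathsf D]g-\Lambda\mathsf B .
\]
The commutator has order three, so the right side is bounded in $H^{s-1}$. On the other hand, $\mathsf G^\alpha=-k^{-s-1/2}\zeta^\alpha\sin(k\psi)+O_{H^{s+1}}(1)$. Hence
\[
\pa_1^{s-1}\Lambda\mathsf G=-k^{1/2}\eta_1^{s-1}\big(\Lambda^{ab}_\alpha\eta_a\eta_b\zeta^\alpha\big)\sin^{(s+1)}(k\psi)+O_{L^2}(1),
\]
which is unbounded in $L^2$. This is a contradiction.
\end{proof}

Let $U(y)\in\C^N$ be a lift of $(y,g(y))$, so that locally $u=e^{i\theta}U(Y)$.

\begin{lemma}\label{lem:geom}
Let $V\in\V_j$ be generic and $u\in\NN_R(V)$.
\begin{itemize}
\item[(i)] Suppose that $u$ is stationary of rank $r$ near two points where $[u]$ takes the same value, and that the two local images have the same germ. Then $\gamma$ takes the same value at these points.
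\item[(ii)] Where $u$ is stationary of rank $r$, the following holds for an open dense set of $y$. The vectors $U,iU,\pa_1U,\dots,\pa_rU$ are independent over $\R$. If $r\le2$, then $U,\pa_1U,\dots,\pa_rU$ are independent over $\C$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Impose the rank condition near both points, together with $[u](D_1)\subset[u](D_2)$ for suitable closed boxes $D_1,D_2$ around them. This defines a class. Subtracting \eqref{graph} on two sections gives $(\gamma_1^{ab}-\gamma_2^{ab})\pa_{ab}g^1=\mathsf B_1^1-\mathsf B_2^1$. By \eqref{sect}, Lemma~\ref{lem:second} applies.

(ii) Let $E(y,g,\pa g)$ be the Gram determinant, over $\C$ if $r\le2$ and over $\R$ if $r=3$. It is a polynomial in $\pa g$. This polynomial is nonzero at each point of the chart, because $N\ge3$ leaves room for $r$-planes with the stated independence.

Suppose that $E$ vanishes on an open part of $\MM$. Take the largest order up to which all derivatives of $E$ in the variables $\pa g$ vanish there. Some derivative $E'$ of that order then has a nonzero gradient in $\pa g$ at some point $y_0$. Adding the condition $E'=0$ on a box defines a class. Differentiating $E'=0$ in $y^1$ gives an equation as in Lemma~\ref{lem:second} with $\bar\Lambda\ne0$, which is impossible.
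\end{proof}

Where (ii) holds, we have, for real vectors $\xi$,
\begin{equation}\label{vert}
\xi\cdot\nabla u\in\C u\quad\Longrightarrow\quad\xi\cdot\nabla Y=0 .
\end{equation}

\subsection{Rigid motion}

\begin{proposition}\label{prop:releq}
Let $V\in\V_j$ be generic and $0\ne u\in\NN_R(V)$. Then either $u$ is a solitary wave, or $r=3$ and, after a Galilei transformation,
\begin{equation}\label{rot}
u(t,x)=e^{i\omega t}U(\varrho,\varphi-\Omega t,x_3),\qquad\Omega>0,
\end{equation}
in cylindrical coordinates.
\end{proposition}

\begin{proof}
We work in a tube \eqref{tube}, over a small ball where Lemma~\ref{lem:geom}(ii) holds. The fibres of $Y(t,\cdot)$ are compact and connected. By Proposition~\ref{prop:image} and Lemma~\ref{lem:geom}(i), $\gamma$ is a function of $Y$ alone. Inserting $u=e^{i\theta}U(Y)$ in \eqref{nls} gives
\[
\big(\Delta Y^a+i(\pa_tY^a+2\nabla\theta\cdot\nabla Y^a)\big)\pa_aU+\big(i\Delta\theta-|\nabla\theta|^2-\pa_t\theta\big)U=f(U)-\gamma^{ab}\pa_{ab}U .
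\]
So if $r\le2$, $\Delta Y$ is also a function of $Y$ alone.

We need one identity. Let $\epsilon\in\{0,1\}$, and let $B(t,\cdot)$ be a Killing field of $\R^3$ with $(\epsilon\pa_t+B\cdot\nabla)Y=0$. Then $(\epsilon\pa_t+B\cdot\nabla-iA)u=0$ for a real function $A$ on the tube. By gauge invariance this operator also annihilates $f(u)$. Its commutator with $i\pa_t+\Delta$ therefore annihilates $u$:
\[
\xi\cdot\nabla u=(\Delta A+i\pa_tA)u,\qquad\xi:=\pa_tB-2\nabla A .
\]
By \eqref{vert}, $\xi$ is tangent to the fibres. Then $\xi\cdot\nabla|u|=0$, so $\Delta A=0$ and $\operatorname{div}\xi=0$. In each case we now find $B$ with $\epsilon=1$ and $\xi=0$.

\emph{Case $r=3$.} The maps $Y(t,\cdot)$ are local isometries onto the same Riemannian manifold. Hence the field $B$ defined by $\pa_tY+B\cdot\nabla Y=0$ is Killing. The fibres are points, so $\xi=0$.

\emph{Case $r=1$.} The fibres are parallel closed surfaces, with constant mean curvature determined by $Y$. By Alexandrov's theorem they are concentric spheres, so $Y$ is a fixed function of $|x-X(t)|$. Take $B=X'(t)$. Then $\xi$ is the gradient of a harmonic function that does not depend on the radius. Such a function is constant, so $\xi=0$.

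\emph{Case $r=2$.} The fibres are closed curves, of length $2\pi\varrho(t,Y)$. Let $K$ be the tangent field of length $\varrho$. Let $e_a=\gamma_{ab}\nabla Y^b$, where $(\gamma_{ab})$ is the inverse of $(\gamma^{ab})$. The flow of $e_a$ maps fibres to fibres, and it dilates their arclength at the rate
\[
\operatorname{div}e_a-\pa_a\log\sqrt{\det\gamma_{bc}},
\]
which depends on $Y$ alone. Hence $[e_a,K]=0$, and $\pa_a\log\varrho$ does not depend on $t$.

The scalar products of $e_1,e_2,K$ are constant on the fibres, so $K$ is Killing. Its orbits are closed, so $K=\mathbf n(t)\times(x-X(t))$ with $|\mathbf n|=1$, and $\varrho$ is the distance to the axis. Since $|\nabla\varrho|=1$, $\varrho$ is a function of $Y$ alone. The gradient of $\mathbf n\cdot x$ has length one and is orthogonal to that of $\varrho$. So $\mathbf n\cdot(x-X)$ is also a function of $Y$ alone, for a suitable choice of $X(t)$ on the axis.

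In this geometry, a divergence free field tangent to the fibres vanishes as soon as its circulation along each fibre does. First take $\epsilon=0$ and $B=K$. The circulation of $\xi$ is $2\pi\varrho^2\,\mathbf n'\cdot\mathbf n=0$. So $\xi=0$, and taking the curl gives $\mathbf n'=0$. Thus $Y$ is a fixed function of $x-X(t)$. Now take $\epsilon=1$ and $B=X'(t)$. The circulation vanishes again, so $\xi=0$.

\emph{Conclusion.} In all cases $\pa_tB=2\nabla A$ and $\pa_tA=0$. Taking the curl shows that the angular velocity $\Omega$ of $B$ is constant. It follows that $\pa_t+B\cdot\nabla-iA$ has the form \eqref{gen}, with $\Omega=0$ if $r\le2$. By Lemma~\ref{lem:uc}, $\X u=0$ everywhere.

Galilei transformations preserve nonradiating solutions and the form \eqref{gen}. Boost $u$ to zero momentum. Since $e^{\sigma\X}$ fixes $u$, its boost component must vanish, so $q=0$. A boost parallel to $\Omega$ (in any direction if $\Omega=0$) and a translation then remove $v$. If $\Omega\ne0$, we obtain \eqref{rot}. If $\Omega=0$, then $u=e^{i\omega t}Q$. Here $\omega\ge0$, since otherwise Rellich's theorem and elliptic unique continuation would give $Q=0$.
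\end{proof}

\section{Non-persistence of rotating relative equilibria}\label{s:rot}

\begin{proposition}\label{prop:rot}
For generic $V\in\V_j$, there is no nonradiating solution of the form \eqref{rot} with $r=3$.
\end{proposition}

The proof is a transversality argument in the spirit of the Sard-Smale theorem. Suppose that such a solution exists, and put $B\cdot\nabla=\Omega\pa_\varphi$. Then
\begin{equation}\label{roteq}
\Delta U-iB\cdot\nabla U-\omega U=f(U),
\end{equation}
and the linearized equation is
\begin{equation}\label{lin}
\Delta\Psi-iB\cdot\nabla\Psi-\omega\Psi=D^2V(U)\Psi .
\end{equation}

\subsection{Symmetries and tangential deformations}
Above a regular value, $[U]$ has finitely many three-dimensional sheets. By shrinking one of them successively, we obtain a piece $\MM$ such that each sheet either contains $\MM$ or is disjoint from it. Hence some small open subset $Z_0$ of $Z$ has as its preimage finitely many connected sets $D_1,\dots,D_n$, each mapped diffeomorphically onto $\MM\cap Z_0$.

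By Lemma~\ref{lem:geom}(i), the transition maps $T_i:D_1\to D_i$ are Euclidean isometries. We have $U\circ T_i=e^{i\theta}U$ on $D_1$, for some function $\theta$. Also $U\circ T_i$ solves \eqref{roteq} with $B$ replaced by $B_i=T_i^*B$. Comparing the two equations and using \eqref{vert}, we get
\[
2\nabla\theta=B_i-B,\qquad B_i\cdot\nabla\theta=|\nabla\theta|^2 .
\]
A Killing field that is a gradient is constant, so $\nabla\theta$ is constant. Since $B_i$ is a pure rotation, the second identity forces $\nabla\theta=0$. Thus $B_i=B$, and elliptic unique continuation gives $U\circ T_i=e^{i\theta}U$ on $\R^3$.

Let $\Gamma$ be the group of maps $\Psi\mapsto e^{-i\theta}\Psi\circ T$ that fix $U$, where $\theta$ is constant and $T$ is an isometry preserving $B$. It acts freely on a finite fibre of $[U]$, so it is finite. We place the origin at a fixed point of $\Gamma$ on the axis. Let $\mathfrak B$ be a ball of integer radius centred at the origin, outside which $|U|<1/(2j)$.

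\begin{lemma}\label{lem:tang}
The $\Gamma$-invariant solutions $\Psi\in H^1(\mathfrak B)$ of \eqref{lin} that satisfy $\int\nabla h(U)\cdot\Psi=0$ for all $h\in\V_j$ form a space of dimension at most $7$.
\end{lemma}

\begin{proof}
Take $h=\chi\,(w^\alpha-g^\alpha(y))$ with $\chi\in C_c^\infty(Z_0)$. All the sets $D_i$ contribute equally to the integral, so $n^\alpha\cdot\Psi=0$ on $D_1$. Thus $\Psi=\xi\cdot\nabla U+iAU$ there, with $\xi$ and $A$ real. By \eqref{roteq} and gauge invariance, \eqref{lin} becomes
\begin{equation}\label{kill}
2\pa_l\xi_m\,\pa_{lm}U+\big(\Delta\xi+2i\nabla A-i[B,\xi]\big)\cdot\nabla U+(i\Delta A+B\cdot\nabla A)U=0 .
\end{equation}

Fix a rational ball $D\Subset D_1$. Consider the solutions \eqref{rot} together with a function $\Psi$ in the weakly compact unit ball of $L^2(D)$. Require that $\Psi$ solves \eqref{lin}, and that $\Psi,iU,\pa_1U,\pa_2U,\pa_3U$ are dependent over $\R$ at each point of $D$. With $(\Omega,\omega)$ in a compact set, this defines a class.

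For nearby elements, $U$ is bounded in $H^{s+2}$ in terms of $\|V'\|_{C^{s+1}}$, by \eqref{roteq}. Equation \eqref{kill} expresses $\Delta\xi$ and $\Delta A$ through lower order terms with coefficients in $H^s$. So $\xi$ and $A$ are bounded in $H^{s+2}_{\rm loc}(D)$. The product of \eqref{kill} with $n^1$ reads
\[
(\pa_l\xi_m+\pa_m\xi_l)\,\pa_lY^a\pa_mY^b\,\pa_{ab}g^1=\rho ,
\]
with coefficients and right side bounded in $H^{s+1}$. By Lemma~\ref{lem:second}, $\xi$ is a Killing field on $D$. Then \eqref{kill} and \eqref{vert} give $2\nabla A=[B,\xi]$. So $\Psi|_D$ lies in a space of dimension at most $7$, and it determines $\Psi$ by unique continuation.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rot}}
Let $w_\ell$ be the component of a function $w$ that is proportional to $e^{i\ell\varphi}$, and put $m_\ell=\omega-\ell\Omega$. Outside $\mathfrak B$ we have $\Delta U_\ell=m_\ell U_\ell$. If $m_\ell<0$, Rellich's theorem shows that $U_\ell$ vanishes there.

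Let $\HH^+$ be the real Hilbert space of $w\in\dot H^1$ such that
\[
\|w\|^2=\|\nabla w\|_2^2+\sum_\ell|m_\ell|\,\|w_\ell\|_2^2<\infty
\]
and $w_\ell=0$ outside $2\mathfrak B$ whenever $m_\ell<0$. Let $\HH$ be the subspace in which these modes vanish outside $\mathfrak B$. The form
\[
\mathfrak q(w,\Psi)=\int\nabla w\cdot\nabla\Psi+\sum_\ell m_\ell\int w_\ell\cdot\Psi_\ell+\int D^2V(U)w\cdot\Psi
\]
is a compact perturbation of the scalar product, because $\sum_{m_\ell<0}\ell^2\|w_\ell\|_2^2\lesssim\|\nabla w\|_2^2$. Let $\Pi$ be the projection onto the kernel of its restriction to $\HH$, and let $n_0$ be the dimension of this kernel.

Let $\mathcal K$ be the space of $\Gamma$-invariant $\Psi\in\HH^+$ such that $\mathfrak q(\HH,\Psi)=0$. Its elements solve \eqref{lin} in $\mathfrak B$. We claim that their restrictions to $\mathfrak B$ form an infinite dimensional space.

To see this, restrict a mode $U_{\ell_1}$ to a sphere where it is nonzero, and extend it homogeneously. Multiply it by a radial cutoff near $\pa\mathfrak B$ and by $(x_1+ix_2)^{l|\Gamma|}$. For large $l$, this gives invariant functions that lie in distinct modes with $m_\ell<0$ and have nonzero trace on $\pa\mathfrak B$. By the Fredholm alternative, any combination of them that satisfies $n_0$ linear conditions can be corrected by an element of $\HH$ so as to lie in $\mathcal K$; we average the correction over $\Gamma$. The correction does not change the traces of these modes, which proves the claim.

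By Lemma~\ref{lem:tang}, we can therefore find a subspace $\mathcal E\subset\V_j$ of dimension $n_0+3$ and $\Psi_1,\dots,\Psi_{n_0+3}\in\mathcal K$ such that
\begin{equation}\label{inj}
h\mapsto\Big(\int\nabla h(U)\cdot\Psi_i\Big)_i\quad\text{is injective on }\mathcal E .
\end{equation}

Consider the class of solutions \eqref{rot} with $|U'|\le1/j$ outside $\mathfrak B$ and $(\Omega',\omega')$ in a compact set. If $m_{\ell_0}=0$ for some $\ell_0$, we add the condition $\omega'=\ell_0\Omega'$. By persistence, for every small $h\in\mathcal E$ the potential $V+h$ has an element $(U_h,\Omega_h,\omega_h)$ of this class. We may choose it to converge to $(U,\Omega,\omega)$ as $h\to0$, uniformly on $\mathfrak B$.

For two small $h,h'\in\mathcal E$, put $w=U_h-U_{h'}$ and $d=|\Omega_h-\Omega_{h'}|+|\omega_h-\omega_{h'}|$. The two values of $m_\ell$ differ by $O(d|m_\ell|)$, and they have the sign of $m_\ell$. So the $U_h$ belong to $\HH$, and they are bounded there by \eqref{roteq}. Subtracting the two equations gives, for $\Psi\in\HH^+$,
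\[
\Big|\mathfrak q(w,\Psi)+\int\nabla(h-h')(U)\cdot\Psi\Big|\le\Big(Cd+o(1)\big(\|w\|+|h-h'|\big)\Big)\|\Psi\| .
\]
Taking $\Psi\in\HH$, we get $\|w\|\lesssim|\Pi w|+d+|h-h'|$. Taking $\Psi=\Psi_i$ and using \eqref{inj}, we then get
\[
|h-h'|\lesssim|\Pi w|+d .
\]
Thus $h$ is a Lipschitz function of $(\Pi U_h,\Omega_h,\omega_h)\in\R^{n_0+2}$. This is impossible, since $h$ fills a ball of dimension $n_0+3$. \qed

\section{Proofs of the main results}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
In $\V_j$, the result follows from Propositions~\ref{prop:releq} and~\ref{prop:rot} and Baire's theorem. The potentials for which the conclusion holds are therefore dense in $\V$. Apply Lemma~\ref{lem:fort} in $\V$ to the classes $\{(V,u):u\in\NN_R(V)\}$, $R\in\mathbb N$, and let $\V_*$ be the resulting dense $G_\delta$ set. For $V\in\V_*$, a nonzero nonradiating solution is a limit of solitary waves of potentials $V_n\to V$. By Lemma~\ref{lem:sol}(i), it is a solitary wave.
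\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
By the dispersive estimate, $e^{-it\Delta}u(t)$ has a weak limit $u_+$. Put $u_-=u(0)$. Duhamel's formula gives, for $\pm\tau>0$ and $t+\tau\ge0$,
\begin{equation}\label{late}
\|e^{-i\tau\Delta}u(t+\tau)-e^{it\Delta}u_\pm\|_\infty\le C|\tau|^{-1/2}.
\end{equation}
For any sequence $x_n$, we have $(e^{it_n\Delta}u_\pm)(\cdot+x_n)\rightharpoonup0$. So every limit of $u(t_n+\cdot,x_n+\cdot)$ satisfies \eqref{rate} and is nonradiating. By Theorem~\ref{thm:rigid}, every nonzero weak limit of translates of $u(t_n)$ is a solitary profile.

Extract such limits one at a time. The squares of their $H^1$ norms add up to at most $R^2$, so by Lemma~\ref{lem:sol}(ii) the process stops after at most $R^2/c_V^2$ steps. All translates of the remainder $r_n$ then tend weakly to zero. The same is true of $e^{is_n\Delta}r_n$ if $s_n$ is bounded, and Lions' lemma gives convergence to zero in $L^q$.

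If $s_n\to\infty$, then $e^{is_n\Delta}\phi_l\to0$ in $L^q$. Also $e^{is_n\Delta}u(t_n)\to0$ in $L^q$, by \eqref{late} with $t=t_n+s_n$ and $\tau=-s_n$. Hence $e^{is_n\Delta}r_n\to0$ in this case too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
We have $\LL\pa_\omega Q=-Q$ and $\langle\LL\pa_\omega Q,\pa_\omega Q\rangle=-m'\ne0$. So $H^1=Q^\perp\oplus\R\pa_\omega Q$, and this sum is orthogonal for $\LL$. Thus \eqref{VK} is equivalent to $\LL\ge0$ on $Q^\perp$. If it holds, $\LL$ is coercive on $Q^\perp$ transversally to the orbit, and stability follows by the energy-momentum method \cite{GSS,DGR,DR}.

Conversely, suppose that $Q$ is stable. Let $u$ start near $Q$, so that it stays within a small distance $\eps$ of $G\cdot Q$. Given $t_n\to\infty$, choose $g_n\in G$ with $\|g_n\cdot u(t_n)-Q\|_{H^1}\le\eps$. Along a subsequence,
\[
g_n\cdot u(t_n)=\phi+r_n,\qquad r_n\rightharpoonup0,\qquad\|\phi-Q\|_{H^1}\le\eps,\qquad\|r_n\|_{H^1}\le2\eps .
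\]
By the preceding proof, $\phi$ is a solitary profile. By Lemma~\ref{lem:sol}(i) and local uniqueness, $\phi=e^{iv\cdot x/2}g\cdot Q_\omega$ with $(v,\omega)$ near $(0,\omega_0)$. Take $2\eps<c_V$. Then $r_n$ contains no further profile, so it tends to zero in $L^q$. This proves the last assertion of the theorem.

We finish with the energy comparison of \cite{CM}. Suppose that $M(u)=m(\omega_0)$. Then $m(\omega)\le m(\omega_0)$. Since $\frac d{d\omega}H(Q_\omega)=-\omega m'(\omega)$ and $m$ is strictly monotone, $H(Q_\omega)\ge H(Q)$. The current of $Q_\omega$ is integrable and divergence free, so $Q_\omega$ has zero momentum and $H(\phi)\ge H(Q_\omega)$. By the Brezis-Lieb lemma and Lemma~\ref{lem:sol}(ii),
\[
H(u(0))=H(\phi)+H(r_n)+o(1)\ge H(Q)+o(1).
\]
So $Q$ is a local minimum of $H$ at fixed mass. Therefore $\LL\ge0$ on $Q^\perp$, which is \eqref{VK}.
\end{proof}

\section{Examples and the link with earlier results}\label{s:ex}

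\subsection{Examples}
If $p_0<2<p_\infty$, the space $\V$ contains all gauge invariant quartic potentials. Among them are those of three-component condensates and of the $N$-component versions of the coupled equations in \cite[Section 8.2]{DR}. Our theorems apply to arbitrarily small perturbations of these systems. If $0<p_\infty<4/3$, the space contains the saturable nonlinearities. In that range every $H^1$ solution is global and bounded, so Theorem~\ref{thm:res} applies to all initial data.

Suppose that, as $t\to\pm\infty$, a bounded solution approaches in $L^2$ a sum of a fixed number of translates of elements of a compact set. It is then nonradiating, because free waves with Schwartz data decay uniformly. So for $V\in\V_*$ there are no breathers, whether periodic, quasi-periodic or chaotic. Nor is any solution a pure multi-soliton, with two or more separating solitons, at both ends of time: every collision is inelastic.

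\subsection{Comparison}
The instability theorem of \cite{GSS} requires $n(\LL)-p(D^2W)$ to be odd. The results of \cite{C,CM} treat the even case for a given equation, under hypotheses on embedded eigenvalues, thresholds and the Fermi golden rule. Theorem~\ref{thm:conv} needs only the non-degeneracy assumptions of the energy-momentum method itself. It holds at once for all solitary waves of a generic equation that satisfy them, radial or not. Genericity of the Fermi golden rule had been established for small solutions of Klein-Gordon equations in \cite{BC}. Theorem~\ref{thm:rigid} plays that role here for solutions of any size.

The attractors of \cite{T1,T2} concern radial data in dimension three, or general data in dimension at least five, and their elements are not identified. Theorem~\ref{thm:res} identifies the limiting profiles for general data in dimension three. In other respects it is weaker than the strongest form of the conjecture. The remainder is shown to be dispersive, but not to approach a single free wave in $H^1$, and the profiles may depend on the sequence of times.

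Finally, the method gives no information on a prescribed potential, and it does not cover $N=1$ or $N=2$. For those values the image of $[u]$ can be open in $Z$, and equation \eqref{graph} is then empty.

\end{document}
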